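\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathrm{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A realization theorem for the ordered $K_0$-groups of simple ASH algebras of real rank zero and stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a simple unital inductive limit of subhomogeneous $\C^*$-algebras with real rank zero, stable rank one and a unique tracial state, whose $K_0$-group realizes every finite piece of every torsion free partially ordered abelian group. Thus the simple algebras in Elliott's original classification conjecture need not have weakly unperforated $K_0$-groups, and every numerical semigroup occurs as a pattern of perforation. We also obtain a simple ASH algebra $B$ of real rank zero and stable rank one such that $M_2(B)$ is stable and $B$ is not.

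\medskip
\noindent{\sl 2020 MR Subject Classification:} Primary 46L35; Secondary 46L80, 19K14.
\end{abstract}

\section*{Introduction}

Elliott's classification program began with the separable nuclear $\C^*$-algebras of real rank zero and stable rank one \cite{Ell}. Large classes of these were classified by Elliott and Gong \cite{EG} and by Dadarlat and Gong \cite{DG}. A main tool is a decomposition theorem: real rank zero forces a connecting map to split, approximately, into a part of small rank and a part with finite dimensional image. Liu \cite{Liu} proved such a theorem for limits of one dimensional non-commutative CW complexes. The classification of these limits is studied in \cite{ALZ,AELL,AEGL}.

All of this work restricts the dimensions of the spectra, which allows one to compare projections by their ranks. It is natural to ask whether real rank zero and stable rank one make the restriction unnecessary. For simple algebras this comes down to asking whether $K_0$ is automatically weakly unperforated. Indeed, Lin \cite{Lin2} showed that a simple unital approximately subhomogeneous (ASH) algebra with real rank zero, stable rank one, a unique trace and weakly unperforated $K_0$-group is tracially AF. More generally, by the recent proof of the Toms--Winter conjecture \cite{EHS,Th}, weak unperforation is equivalent to $\mathcal Z$-stability for non-elementary simple separable nuclear algebras of real rank zero and stable rank one.

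Simple nuclear algebras whose $K_0$-groups are not weakly unperforated were found by Villadsen \cite{V1}, and further examples were given in \cite{EV,To}, but these constructions do not provide real rank zero. On the algebraic side, R\o rdam \cite{Ror} and Ortus, Pardo and Perera \cite{OPP} constructed strongly perforated simple Riesz groups, and raised the question whether such groups can come from $\C^*$-algebras of real rank zero and stable rank one. This is tied to the question whether stability of $M_2(B)$ implies stability of $B$ in that class. It does when $K_0(B)$ is weakly unperforated (see \cite{AL}).

We will show that weak unperforation is not automatic, even for ASH algebras with a unique trace. In fact, the ordered $K_0$-groups in this class satisfy no implication between finitely many linear inequalities, other than those valid in all torsion free partially ordered groups. Theorem \ref{main} gives a single simple unital ASH algebra $A$, of real rank zero and stable rank one and with a unique tracial state, which has the following two properties.
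\begin{itemize}
\item[(1)] If $G$ is a torsion free partially ordered abelian group, generated as a group by a finite set $F$, then there is a homomorphism $\kappa:G\to K_0(A)$ such that $\kappa(x)\geq0\Leftrightarrow x\geq0$ for all $x\in F$.
\item[(2)] There are projections $r_1,r_2,\dots$ over $A$ with $[1]\leq2[r_i]$ and $[1]\nleq[r_1]+\cdots+[r_i]$ for all $i$.
\end{itemize}
We know of no earlier simple nuclear $\C^*$-algebra of real rank zero and stable rank one whose $K_0$-group fails to be weakly unperforated. The connecting maps of our system do split into a part of small rank and a part with finite dimensional image. So a decomposition theorem alone does not lead to comparison.

Several ideas come from earlier work. Keeping a Chern class obstruction alive through Cartesian powers is due to Villadsen \cite{V1}, as is twisting point evaluations by line bundles \cite{V2}. Property (2) is modelled on R\o rdam's example \cite{Ror}, and vector bundles were used to detect the gaps of certain numerical semigroups in \cite{RV,EV}. To these we add two ingredients. First, tensoring with a line bundle over $PU(2^a)$ carries out the rounding operation of integer programming \cite{Ch,BJ}; this produces all finite patterns of perforation. Second, a small perturbation of a direct sum of $N$ self-adjoint operator fields has a spectral subspace near zero which embeds in a trivial bundle of rank independent of $N$. The perturbation is the coupling of operator colligations of Liv\v sic and Brodski\u\i\ \cite{Br}. It lets us open a spectral gap at a bounded cost, while the obstruction grows linearly in $N$.

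Section 1 introduces the building blocks and the obstruction. Section 2 constructs the vector bundles, and Section 3 constructs the connecting maps. The main theorem and its consequences are proved in Section 4, where we also say what remains open.

\section{Preliminaries}

\begin{notation}\label{modules}
Throughout, $Z$ is a nonempty finite CW complex, not necessarily connected. We identify a complex vector bundle over $Z$ with its Hilbert $C(Z)$-module of sections, and write $\theta_n=C(Z)^n$. For Hilbert $C(Z)$-modules $H,H'$, we write $H\preceq H'$ if there is a module map $H\to H'$ preserving inner products. Such an embedding is not required to be adjointable. The adjointable and the compact operators on $H$ are denoted by $\LL(H)$ and $\K(H)$.

For a self-adjoint $b\in\LL(H)$ and an open set $U\subset\mathbb R$, put $H(b\in U)=\overline{f(b)H}$, where $f$ is any continuous function which is nonzero exactly on $U$. We write $H(b>\delta)$, $H(|b|<\eta)$, and so on. We will use three standard facts.
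\begin{itemize}
\item[(a)] If $\iota:H\to H'$ is an embedding and $u,u':H''\to H$ are compact, then $\iota u$ is compact, hence adjointable, and $(\iota u)^*(\iota u')=u^*u'$.
\item[(b)] If $g\in\K(H)_+$ and $R=\overline{gH}$, then $g$ is compact as a map $H\to R$, and $g|_R$ is a strictly positive element of $\K(R)$.
\item[(c)] If $x:H\to H'$ is adjointable, $g\in\LL(H)_+$ and $C^{-1}g^2\leq x^*x\leq Cg^2$ for some $C>0$, then $|x|\xi\mapsto x\xi$ extends to an embedding of $\overline{gH}=\overline{|x|H}$ into $H'$.
\end{itemize}
For (a) it suffices to consider rank one operators, and for (b) one writes $g=g^{1/3}g^{1/3}g^{1/3}$.
\end{notation}

\begin{notation}\label{order}
All Chern classes are reduced modulo 2. For $\xi\in K^0(Z)$, define
$$
\chi_\xi(t)=\sum_{j\geq0}c_j(\xi)\,t^{\,{\rm rank}\,\xi-j}\in H^*(Z;\mathbb F_2)[t,t^{-1}],
$$
the formula being read on each component of $Z$. Let $v(\xi)$ be the least exponent of $t$ whose coefficient is nonzero. Then $v(\xi)\geq0$ if $\xi$ is the class of a vector bundle, and $v(\xi+[\theta_n])=v(\xi)+n$. The value of $v$ on a disjoint union is the minimum of its values on the pieces. For $\xi'\in K^0(Z')$, let $\xi\boxplus\xi'\in K^0(Z\times Z')$ be the sum of the two pullbacks. The Whitney and K\"unneth formulas give
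$$
v(\xi\boxplus\xi')=v(\xi)+v(\xi').
$$
\end{notation}

\begin{definition}\label{block}
A \emph{block} over $Z$ is a triple $(A,H,c)$ such that
\begin{itemize}
\item[(i)] $H$ is a nonzero Hilbert $C(Z)$-module with $H\preceq\theta_n$ for some $n$;
\item[(ii)] $A$ is a separable unital $\C^*$-subalgebra of $\LL(H)$, and $c$ is a strictly positive element of $\K(H)$ commuting with $A$;
\item[(iii)] the restriction of $A$ to $H(c<\delta)$ is finite dimensional for some $\delta>0$.
\end{itemize}
We often refer to $A$ itself as a block.
\end{definition}

The fibres of $H$ have dimension at most $n$, so $A$ is subhomogeneous. In particular its irreducible representations are finite dimensional. The next lemma shows that, as for an Elliott--Thomsen algebra acting on a module of sections over $(0,1)$, the quotient by the compact operators is finite dimensional.

\begin{lemma}\label{enlarge}
Let $(A,H,c)$ be a block, with $\delta$ as in {\rm(iii)}. For $0<\eps<\delta$, put
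$$
J_\eps=\overline{(c-\eps)_+\K(H)(c-\eps)_+},\qquad A_\eps=A+J_\eps.
$$
Then $(A_\eps,H,\min(c,\eps))$ is a block and $A_\eps/J_\eps$ is finite dimensional. The algebras $A_\eps$ increase as $\eps$ decreases, and their union is dense in $A+\K(H)$.
\end{lemma}

\begin{proof}
Since $A$ commutes with $c$, it multiplies $J_\eps$ into itself, so $A_\eps$ is a separable $\C^*$-algebra. The element $\min(c,\eps)$ acts on $J_\eps$ as the scalar $\eps$, and $J_\eps$ vanishes on $H(c<\eps)$. Hence we have a block. Choose a continuous function $f$ which is $0$ on $[0,\eps]$ and $1$ on $[\delta,\infty)$. If $a\in A$ vanishes on $H(c<\delta)$, then $a=f(c)af(c)\in J_\eps$. Thus $A_\eps/J_\eps$ is finite dimensional. The last statement holds because $c$ is strictly positive.
\end{proof}

\begin{definition}
Let $(A,H,c)$ be a block. For a projection $p\in M_k(A)$, we write $pH$ for its range in $H^k$. A pair $(p,q)$ of projections in matrix algebras over $A$ is \emph{obstructed} if there are vector bundles $P,Q$ over $Z$ with
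$$
P\preceq pH,\qquad qH\preceq Q,\qquad v([Q]-[P])<0.
$$
We call $(P,Q)$ a \emph{witness} for $(p,q)$.
\end{definition}

This condition is not affected if $A$ is replaced by $A_\eps$. If $(p,q\oplus r)$ is obstructed, then so is $(p,q)$. We use $\precsim$ for Murray--von Neumann subequivalence.

\begin{lemma}\label{obstruction}
If $(p,q)$ is obstructed, then $p\not\precsim q$.
\end{lemma}

\begin{proof}
If $p\precsim q$, then $P\preceq Q$. The identity of $P$ is compact, so the embedding is adjointable by \ref{modules}(a). Hence $[Q]-[P]$ is the class of a vector bundle, and $v([Q]-[P])\geq0$.
\end{proof}

\begin{notation}\label{powers}
For a module $H$ over $Z$, let $H^{(N)}$ be the direct sum of its pullbacks along the $N$ coordinate projections $Z^N\to Z$. An operator $a$ on $H$ induces a diagonal operator $a^{(N)}$ on $H^{(N)}$. If $(A,H,c)$ is a block, so is $(A^{(N)},H^{(N)},c^{(N)})$, where $A^{(N)}=\{a^{(N)}:a\in A\}$. If $(P,Q)$ is a witness, then \ref{order} gives
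\begin{equation}\label{gain}
v\big([Q^{(N)}\oplus\theta_K]-[P^{(N)}]\big)\leq K-N.
\end{equation}
So an obstruction survives the addition of any summand which embeds in a trivial bundle of rank independent of $N$, provided $N$ is large.
\end{notation}

\section{Perforation results}

The space in the following lemma is the projective unitary group $PU(\mu)$, and the result is contained in \cite{BB}. We include a short proof.

\begin{lemma}\label{PU}
Let $\mu\geq2$ be a power of two. There are a closed connected manifold $Y_\mu$ and a line bundle $L$ over it such that $L^{\oplus\mu}$ is trivial and $c_1(L)^{\mu-1}\neq0$.
\end{lemma}

\begin{proof}
Let $L$ be the hyperplane bundle and $T$ the tangent bundle of $\mathbb{CP}^{\mu-1}$. Then $L^{\oplus\mu}\cong T\oplus\theta_1$, so the total Chern class of $T$ is $(1+c_1(L))^\mu=1$ modulo 2. Let $Y_\mu$ be the bundle of unitary frames of $T$. The pullback of $L^{\oplus\mu}$ to $Y_\mu$ is trivial. The map $Y_\mu\to\mathbb{CP}^{\mu-1}$ is a tower of sphere bundles of vector bundles stably isomorphic to pullbacks of $T$. Their Euler classes vanish modulo 2. By the Gysin sequence, the map is injective on cohomology with coefficients in $\mathbb F_2$.
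\end{proof}

In particular, $v(L^{\oplus d})=0$ over $Y_\mu$ for $0\leq d<\mu$.

\begin{notation}
Let $\mathcal F$ be the smallest set of functions $\ZZ^r\to\ZZ$ which contains the group homomorphisms and is closed under addition and under $f\mapsto\lfloor f/2\rfloor$.
\end{notation}

The next lemma is a form of the cutting plane theorem of Chv\'atal \cite{Ch}; see \cite{BJ} for its formulation by functions, and \cite{GVW} for the fact that division by two suffices. We prove the version that we need.

\begin{lemma}\label{cuts}
Let $\Sigma\subset\ZZ^r$ be finite, and suppose that some homomorphism $\lambda_0:\ZZ^r\to\ZZ$ is strictly positive on $\Sigma$. If $g\in\ZZ^r$ is not in the monoid generated by $\Sigma$, then there is $f\in\mathcal F$ with $f\geq0$ on $\Sigma$ and $f(g)<0$.
\end{lemma}

\begin{proof}
We regard $(a,b)\in\ZZ^\Sigma\times\ZZ$ as the inequality $a\cdot x\leq b$ in an unknown $x\in\ZZ^\Sigma$. Let $(\delta_e)_{e\in\Sigma}$ be the standard basis. Call a set $\mathcal C$ of inequalities \emph{closed} if it contains $(0,0)$, is closed under addition and under the halving operation $(a,b)\mapsto(\lfloor a/2\rfloor,\lfloor b/2\rfloor)$, and, for every $e$, contains $(-\delta_e,0)$ and some $(\delta_e,k)$.

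We claim that a closed set with no integer solution contains some $(0,b)$ with $b<0$. Say that $e$ is \emph{pinned} if $\pm(\delta_e,k_e)\in\mathcal C$ for some $k_e$. We use induction on the number of elements which are not pinned.

If every $e$ is pinned, then $x=(k_e)$ violates some $(a,b)\in\mathcal C$. Adding suitable multiples of $\pm(\delta_e,k_e)$ gives $(0,b-a\cdot x)\in\mathcal C$, as required.

Now let $e$ be an element which is not pinned, and suppose that the claim fails for $\mathcal C$. Then $(\delta_e,k)\in\mathcal C$ forces $k\geq0$. Take the least such $k$, and put
$$
\mathcal C'=\{u:\ u+m(\delta_e,k)\in\mathcal C\ \text{for some integer}\ m\geq0\}.
$$
Here $m$ can always be increased. Taking it even, we see that $\mathcal C'$ is closed under halving. So $\mathcal C'$ is a closed set containing $\mathcal C$, and $e$ is pinned in $\mathcal C'$. By induction, $(0,b)\in\mathcal C'$ for some $b<0$. Therefore $(2^j\delta_e,2^jk+b)\in\mathcal C$ for large $j$. Halving $j$ times gives $(\delta_e,k+\lfloor b/2^j\rfloor)\in\mathcal C$, contrary to the choice of $k$. This proves the claim.

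Let $\mathcal C$ be the set of those $(a,b)$ for which some $f\in\mathcal F$ satisfies $a_e\leq f(e)$ for all $e\in\Sigma$ and $b\geq f(g)$. It is closed: the functions $0$ and $\lambda_0$ supply $(-\delta_e,0)$ and $(\delta_e,\lambda_0(g))$. An integer solution $x$ would satisfy $x_e\geq0$ and $\sum_ex_e\lambda(e)\leq\lambda(g)$ for every homomorphism $\lambda$, so that $\sum_ex_ee=g$. Thus there is no solution, and the claim provides $f$.
\end{proof}

\begin{lemma}\label{rounding}
For every $f\in\mathcal F$, there are a power of two $s\geq1$, a closed connected manifold $X$ and a homomorphism $\kappa:\ZZ^r\to K^0(X)$ such that, for every $x\in\ZZ^r$,
$$
\kappa(x)=sf(x)[\theta_1]+[E_x]
$$
for some vector bundle $E_x$ with $v(E_x)=0$.
\end{lemma}

\begin{proof}
If $f$ is a homomorphism, take $X$ to be a point, $s=1$, $\kappa=f$ and $E_x=0$.

If $f$ and $f'$ have the required data with the same $s$, then $\kappa\boxplus\kappa'$ on $X\times X'$ serves for $f+f'$. Replacing $\kappa$ by $\kappa\boxplus\kappa$ doubles $s$, so the two values of $s$ can always be made equal.

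Suppose that $(s,X,\kappa)$ serves for $f$, and put $\mu=2s$. Over $X\times Y_\mu$, define $\kappa'(x)=\kappa(x)\otimes[L]$, omitting pullbacks from the notation. Write $sf(x)=\mu\lfloor f(x)/2\rfloor+d$ with $d\in\{0,s\}$. As $L^{\oplus\mu}$ is trivial,
$$
\kappa'(x)=\mu\lfloor f(x)/2\rfloor[\theta_1]+[E'_x],\qquad E'_x=(E_x\oplus\theta_d)\otimes L.
$$
With $y=c_1(L)$, the constant term of $\chi_{E'_x}(t)$ is $y^d\chi_{E_x}(y)$. Its component in $H^*(X)\otimes H^{2d}(Y_\mu)$ is $\chi_{E_x}(0)\otimes y^d$, which is nonzero because $d<\mu$. Hence $v(E'_x)=0$, and $(\mu,X\times Y_\mu,\kappa')$ serves for $\lfloor f/2\rfloor$.
\end{proof}

\begin{proposition}\label{seed}
Let $(G,G^+)$ be a torsion free partially ordered abelian group, generated as a group by a finite set $F$. There are a finite CW complex $X$ and a homomorphism $\kappa:G\to K^0(X)$ such that $\kappa(x)$ is the class of a vector bundle for $x\in F\cap G^+$, and $v(\kappa(x))<0$ for $x\in F\setminus G^+$.
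\end{proposition}

\begin{proof}
Identify $G$ with $\ZZ^r$, and put $\Sigma=(F\cap G^+)\setminus\{0\}$. Since $G^+\cap-G^+=\{0\}$, no nonempty sum of elements of $\Sigma$ is zero. So the convex hull of $\Sigma$, a rational polytope, does not contain $0$, and there is a homomorphism $\lambda_0$ as in Lemma \ref{cuts}.

For each $g\in F\setminus G^+$, choose $f_g$ by Lemma \ref{cuts}, and then $(s_g,X_g,\kappa_g)$ by Lemma \ref{rounding}. For $e\in\Sigma$, the class $\kappa_g(e)$ is that of a vector bundle, while $v(\kappa_g(g))=s_gf_g(g)<0$. Let $X$ be the disjoint union of the $X_g$, and let $\kappa=(\kappa_g)_g$. If $F\subset G^+$, take a point and $\kappa=0$.
\end{proof}

\section{Approximation results}

We begin with the perturbation lemma. The essential point is that $K$ does not depend on $N$.

\begin{lemma}\label{coupling}
Let $H$ be a Hilbert $C(Z)$-module, let $b\in\LL(H)$ be self-adjoint, and let $\Phi:H\to\theta_K$ be a compact operator such that $b^2+\Phi^*\Phi$ is invertible. For every $N\geq1$ and $\eps>0$, there are a self-adjoint $b'\in\LL(H^{(N)})$ and $\eta_0>0$ such that
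\begin{itemize}
\item[\rm(1)] $b'-b^{(N)}$ is compact, has norm less than $\eps$, and vanishes on $(\ker\Phi)^{(N)}$;
\item[\rm(2)] $H^{(N)}(|b'|<\eta)\preceq\theta_K$ for $0<\eta\leq\eta_0$.
\end{itemize}
Suppose in addition that a $\C^*$-algebra $A$ acts on $H$, commuting with $b$, and acts on $\theta_K$ by constant matrices, and that $\Phi$ is $A$-linear. Then $b'$ and the embedding in {\rm(2)} are $A$-linear.
\end{lemma}

\begin{proof}
Let $\Phi_j:H^{(N)}\to\theta_K$ be the pullback of $\Phi$ on the $j$th summand, and zero on the others. Put $\Psi=\sum_j\Phi_j$ and
$$
b'=b^{(N)}+it\sum_{j<l}(\Phi_j^*\Phi_l-\Phi_l^*\Phi_j).
$$
This operator is self-adjoint, and (1) holds for small $t>0$. Consider
$$
T=b'+it\Psi^*\Psi=(b+it\Phi^*\Phi)^{(N)}+2it\sum_{j<l}\Phi_j^*\Phi_l.
$$

We check that $b+it\Phi^*\Phi$ is invertible. Represent $\LL(H)$ faithfully on a Hilbert space, and suppose that $(b\pm it\Phi^*\Phi)\xi_m\to0$ for unit vectors $\xi_m$. The imaginary part of the inner product with $\xi_m$ shows that $\Phi^*\Phi\xi_m\to0$. Then $b\xi_m\to0$ as well, contrary to the hypothesis. So the operator and its adjoint are both bounded below.

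Thus $T$ is a triangular matrix with invertible diagonal entries, and hence is invertible. Since $T^*T\leq2b'^2+2t^2\|\Psi\|^2\Psi^*\Psi$, there are $C,\eta_0>0$ with
$$
b'^2+C\Psi^*\Psi\geq2\eta_0^2.
$$
Let $0<\eta\leq\eta_0$ and $g=(\eta-|b'|)_+$. Then $gb'^2g\leq\eta_0^2g^2$, and therefore
$$
C^{-1}\eta_0^2\,g^2\leq(\Psi g)^*(\Psi g)\leq\|\Psi\|^2g^2.
$$
Now (2) follows from \ref{modules}(c). Under the additional hypothesis, every $\Phi_j$ and $\Phi_j^*$ is $A$-linear. Hence so are $b'$, $\Psi g$, $|\Psi g|$ and the resulting embedding.
\end{proof}

\begin{notation}
For the rest of this section, fix a block $(A,H,c)$ over $Z$, an embedding $\iota:H\to\theta_n$, and a finite set $\PP$ of obstructed pairs of projections in $M_k(A)$, each with a chosen witness. A unital homomorphism $\phi$ from $A$ to a block $A'$ is called \emph{admissible} if $(\phi(p),\phi(q))$ is obstructed for every $(p,q)\in\PP$.
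\end{notation}

\begin{lemma}\label{rr}
Let $h\in A$ be self-adjoint and let $\eps>0$. There is an admissible homomorphism $\phi:A\to A'$ such that $\phi(h)$ is within $5\eps$ of an invertible self-adjoint element of $A'$.
\end{lemma}

\begin{proof}
The algebra $A/(A\cap\K(H))$ is finite dimensional. After adding a real scalar of modulus less than $\eps$, we may assume that $h$ is invertible modulo $\K(H)$. If $h$ is invertible, take $\phi={\rm id}$. Otherwise there are an irreducible representation $\rho:A\to B(W)$ and a unit vector $w\in W$ with $\rho(h)w=0$.

Choose $\eta_1>0$ such that $g_0=(\eta_1-|h|)_+$ is compact. Put $\Phi=\iota g_0:H\to\theta_n$. Then $h^2+\Phi^*\Phi=h^2+g_0^2$ is invertible. Fix $N>kn\dim W$, and let $h'$ and $\eta_0$ be given by Lemma \ref{coupling}. Put
$$
\eta=\min(\eta_0,\eta_1,\eps),\qquad g=(\eta-|h'|)_+,\qquad R=H^{(N)}(|h'|<\eta).
$$
Then $R\preceq\theta_n$. The operator $g$ is compact, because $h'-h^{(N)}$ and $(\eta-|h^{(N)}|)_+$ are compact.

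Let $f(\lambda)=\max(-\eta,\min(2\lambda,\eta))$ and $s=f(h')|_R$. Define
\begin{align*}
H'&=H^{(N)}\oplus(W\otimes R),& A'&=A^{(N)}\oplus\big(B(W)\otimes\C^*(1,s)\big),\\
c'&=c^{(N)}\oplus(1\otimes g|_R),& \phi(a)&=a^{(N)}\oplus(\rho(a)\otimes1).
\end{align*}
On $R(g<\eta/2)$ we have $s^2=\eta^2$, so $(A',H',c')$ is a block. If $(P,Q)$ is the witness for $(p,q)\in\PP$, then
$$
P^{(N)}\preceq\phi(p)H',\qquad\phi(q)H'\preceq Q^{(N)}\oplus\theta_{kn\dim W}.
$$
By \eqref{gain}, $\phi$ is admissible.

On $H^{(N)}\oplus(w\otimes R)$, consider the self-adjoint operator
$$
y=\begin{pmatrix}h'&g\\ g&-h'|_R\end{pmatrix}.
$$
Its square is diagonal, with entries $h'^2+g^2\geq\eta^2/2$. So $y$ is invertible, and $\|y-h^{(N)}\oplus0\|<3\eps$. Choose an invertible self-adjoint operator $h_0$ on $w^\perp$ within $\eps$ of the restriction of $\rho(h)$. Then $y\oplus(h_0\otimes1)$ is an invertible self-adjoint operator on $H'$ within $3\eps$ of $\phi(h)$.

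The function $\lambda-f(\lambda)$ vanishes at $\pm\eta$, so $h'|_R-s\in\K(R)$ by \ref{modules}(b). It follows that $y\oplus(h_0\otimes1)\in A'+\K(H')$. Enlarging $A'$ by Lemma \ref{enlarge} completes the proof.
\end{proof}

\begin{lemma}\label{sr}
Let $x\in A$ and $\eps>0$. There is an admissible homomorphism $\phi:A\to A'$ such that $\phi(x)$ is within $\eps$ of an invertible element of $A'$.
\end{lemma}

\begin{proof}
After adding a small scalar, we may assume that the image of $x$ in $A/(A\cap\K(H))$ is invertible. This image is an exponential, so it lifts to an invertible element of $A$. Multiplying by the inverse of the lift and adjusting $\eps$, we reduce to the case $x-1\in\K(H)$. We may also assume that $x$ is not invertible. Then there are an irreducible representation $\rho:A\to B(W)$ and a unit vector $w\in W$ with $\rho(x)w=0$.

Write $x-1$ as a product of two elements of $\K(H)$. By \ref{modules}(a), we obtain $x=1+uu'$ with compact operators $u:\theta_n\to H$ and $u':H\to\theta_n$. Fix $N>kn\dim W$, and define
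\begin{align*}
H'&=H^{(N)}\oplus(W\otimes\theta_n),& A'&=A^{(N)}\oplus\LL(W\otimes\theta_n),\\
c'&=c^{(N)}\oplus1,& \phi(a)&=a^{(N)}\oplus(\rho(a)\otimes1).
\end{align*}
This is a block, and $\phi$ is admissible by \eqref{gain}.

Let $u_j,u'_j$ be the pullbacks of $u,u'$ along the $j$th coordinate projection. For $t>0$, let $X_j(t)$ act on the sum of the $j$th summand of $H^{(N)}$ and $w\otimes\theta_n$ by
$$
\begin{pmatrix}1&u_j\\0&t\end{pmatrix}\begin{pmatrix}1&0\\u'_j&t\end{pmatrix}=\begin{pmatrix}1+u_ju'_j&tu_j\\ tu'_j&t^2\end{pmatrix},
$$
and as the identity on the remaining summands of $H'$. It is an invertible element of $1+\K(H')$. If $e\in B(W)$ is the projection onto $\mathbb Cw$, then
$$
\lim_{t\to0}X_1(t)\cdots X_N(t)=x^{(N)}\oplus\big((1-e)\otimes1\big).
$$
Multiplying this limit on the left by $1\oplus(\rho(x)\otimes1)$ gives $\phi(x)$. Both factors are limits of invertible elements of $A'+\K(H')$, hence so is $\phi(x)$. Now apply Lemma \ref{enlarge}.
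\end{proof}

The maps in the last two lemmas do not make elements full, since $A'$ retains the finite dimensional quotient of $A$. To correct this, we first cut $H^{(N)}$ down to a submodule on which that quotient is carried by a part of bounded size. Point evaluations can then be attached to this part.

\begin{lemma}\label{simple}
Let $0\neq a\in A_+$ and $m\geq1$. There are a block $A'$, a unital homomorphism $\phi:A\to A'$, a projection $e_1\in A'$ and a projection $r$ in a matrix algebra over $A'$ such that
\begin{itemize}
\item[\rm(1)] $\phi(a)$ is full in $A'$;
\item[\rm(2)] $e_1$ commutes with $\phi(A)$, the homomorphism $(1-e_1)\phi(\cdot)$ factors unitally through a full matrix algebra, and $\tau(e_1)\leq1/m$ for every tracial state $\tau$ on $A'$;
\item[\rm(3)] $1\precsim r\oplus r$;
\item[\rm(4)] $(\phi(p),\phi(q)\oplus r)$ is obstructed for every $(p,q)\in\PP$.
\end{itemize}
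\end{lemma}

\begin{proof}
\emph{Step 1: Cutting down the module.} Choose $\delta>0$ so small that the restriction $D$ of $A$ to $H(c<\delta)$ is finite dimensional, and that
$$
P\preceq pH(c>\delta)
$$
for each pair $(p,q)\in\PP$ with its witness $(P,Q)$. To see that the second condition can be met, let $u:P\to pH$ be an embedding, and let $f_\delta:[0,\infty)\to[0,1]$ be continuous, zero on $[0,\delta]$ and one on $[2\delta,\infty)$. As $u$ is compact, $f_\delta(c)u\to u$ in norm when $\delta\to0$. For small $\delta$, the polar decomposition of $f_\delta(c)u$ gives the embedding.

Let $W_0$ be the direct sum of the irreducible representations of $D$, one from each class, regarded as a representation of $A$. (If $D=0$, then $W_0=0$.) Let $e^j_{ll'}$ be matrix units for $D$, and let $w^j_l$ be the corresponding basis of $W_0$. Then
$$
\iota_0(\xi)=\sum_{j,l}w^j_l\otimes\iota(e^j_{1l}\xi)
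$$
defines an $A$-linear embedding of $H(c<\delta)$ into $W_0\otimes\theta_n$.

Let $\sigma:A\to B(W)$ be a unital finite dimensional representation with $\sigma(a)\neq0$ and $\dim W\geq m$. Put
$$
K=n\dim W_0\dim W,\qquad\text{and fix }N>(k+1)K.
$$

Let $b=c-\delta/2$ and $g_0=(\delta/4-|b|)_+$. The operator $g_0$ is compact, has range in $H(c<\delta)$, and vanishes on $H(c>\delta)$. The map $\Phi=\iota_0g_0$ is compact and $A$-linear, and $b^2+\Phi^*\Phi=b^2+g_0^2$ is invertible. Lemma \ref{coupling} gives an operator $b'$ commuting with $A^{(N)}$, and a number $\eta_0$. Choose $0<\eta<\min(\eta_0,\delta/2,1)$, and put
\begin{align*}
H_1&=H^{(N)}(b'>-\eta),& g_1&=(b'+\eta)_+,\\
R&=H^{(N)}(|b'|<\eta),& g&=(\eta-|b'|)_+.
\end{align*}
Since $b'$ equals $-\delta/2$ modulo compact operators, $g_1$ and $g$ are compact. Both $H_1$ and $R$ are $A$-invariant, and $R$ embeds $A$-linearly in $W_0\otimes\theta_n$. In particular, $A$ acts on $R$ through a finite dimensional algebra, and $W\otimes R\preceq\theta_K$.

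On the submodule $H(c>\delta)^{(N)}$ we have $b'=b^{(N)}\geq\delta/2$. So this submodule is contained in $H_1$, and
\begin{equation}\label{lower}
P^{(N)}\preceq p^{(N)}H_1\qquad\text{for }(p,q)\in\PP.
\end{equation}

\medskip
\emph{Step 2: The new block.} Put $J=Nn\dim W$, and choose a power of two $\mu>2(k+1)J$. Pull all modules and operators back to $Z^N\times Y_\mu$, and let $L$ be the line bundle of Lemma \ref{PU}. Define
\begin{align*}
H'&=H_1\oplus(W\otimes R)\oplus(W\otimes L^{\oplus Nn}),\\
c'&=g_1|_{H_1}\oplus(1\otimes g|_R)\oplus1,\\
\phi(x)&=x^{(N)}|_{H_1}\oplus(\sigma(x)\otimes1)\oplus(\sigma(x)\otimes1).
\end{align*}
Let $e_1,e_2,e_3$ be the projections onto the three summands.

Choose a continuous function $\alpha:\mathbb R\to[0,1]$ which is one on $(-\infty,-\eta/2]$ and zero on $[0,\infty)$. Then $\alpha(b')H_1\subset R$. For $w\in W$, define
$$
T_w:H_1\to W\otimes R,\qquad T_w\xi=w\otimes\alpha(b')\xi.
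$$
This map is adjointable, with $T_w^*(w'\otimes\xi)=\langle w,w'\rangle\alpha(b')\xi$. Let $A'\subset\LL(H')$ be generated by the operators $T_w$ and the algebra
$$
A^{(N)}|_{H_1}\oplus(B(W)\otimes1)\oplus\LL(W\otimes L^{\oplus Nn}).
$$
It contains $\phi(A)$. Since $\alpha(b')g_1=\alpha(b')g$, it commutes with $c'$.

Put $R_-=H^{(N)}(-\eta<b'<-\eta/2)$ and $R_+=H^{(N)}(\eta/2<b'<\eta)$. Then
$$
H'(c'<\eta/2)=\big((\mathbb C\oplus W)\otimes R_-\big)\oplus(W\otimes R_+).
$$
The operator $\alpha(b')$ is one on $R_-$ and zero on $R_+$. So the restriction of $A'$ to this submodule is contained in
$$
\big(B(\mathbb C\oplus W)\otimes A^{(N)}|_{R_-}\big)\oplus\big(B(W)\otimes1\big),
$$
which is finite dimensional by Step 1. Thus $(A',H',c')$ is a block.

\medskip
\emph{Step 3: Comparison of $e_1$.} Fix a unit vector $w\in W$, and let $e_w\leq e_2$ be the projection onto $w\otimes R$. Let $\ell\leq e_3$ be the projection onto one copy of $L$. Over $A'$ we have
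$$
e_2\sim e_w^{\oplus\dim W},\qquad e_3\sim\ell^{\oplus J}.
$$
As $L^{\oplus\mu}$ is trivial, $\ell^{\oplus\mu}$ is a sum of $\mu$ mutually equivalent orthogonal projections in $M_\mu(A')$, each with range isomorphic to $\theta_1$. Let $d$ be the sum of $Nn$ of them.

The operator $\beta=(1-\alpha(b')^2)^{1/2}|_{H_1}$ is a function of $g_1|_{H_1}$ vanishing at zero, so it is compact. Choose an embedding $\iota_1$ of $H_1$ into $dH'\cong\theta_{Nn}$. Then $\iota_1\beta$ is compact, and
$$
T_w^*T_w+(\iota_1\beta)^*(\iota_1\beta)=e_1.
$$
Therefore
\begin{equation}\label{small}
e_1\precsim e_w\oplus d
\end{equation}
over $A'+\K(H')$. After enlarging $A'$ by Lemma \ref{enlarge}, we may assume that \eqref{small} holds over $A'$.

\medskip
\emph{Step 4: Verification.} Since $\sigma(a)\neq0$, the ideal generated by $\phi(a)$ contains $e_2$ and $e_3$. By \eqref{small} it also contains $e_1$. This proves (1).

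The map $(1-e_1)\phi(\cdot)$ factors through $B(W)$. If $\tau$ is a tracial state on $A'$, then $\tau(d)=Nn\,\tau(\ell)=\tau(e_3)/\dim W$. Hence
$$
\tau(e_1)\leq\tau(e_w)+\tau(d)=\frac{\tau(e_2)+\tau(e_3)}{\dim W}\leq\frac1m,
$$
which proves (2).

Put $r=e_2\oplus\ell^{\oplus(J+\mu/2)}$. By \eqref{small},
$$
1=e_1+e_2+e_3\precsim(e_2\oplus\ell^{\oplus\mu})\oplus e_2\oplus\ell^{\oplus J}\precsim r\oplus r,
$$
which proves (3).

Finally, let $(p,q)\in\PP$ have witness $(P,Q)$. By \eqref{lower}, $P^{(N)}\preceq\phi(p)H'$. Moreover,
$$
(\phi(q)\oplus r)H'\preceq Q'=Q^{(N)}\oplus\theta_{(k+1)K}\oplus L^{\oplus((k+1)J+\mu/2)}.
$$
There are fewer than $\mu$ copies of $L$ here, so their sum has $v=0$ over $Y_\mu$. By \ref{order} and \eqref{gain},
$$
v([Q']-[P^{(N)}])\leq(k+1)K-N<0.
$$
This proves (4).
\end{proof}

\section{Realization theorem}

\begin{theorem}\label{main}
There is a simple separable unital $\C^*$-algebra $A$ which is an inductive limit of subhomogeneous $\C^*$-algebras, has real rank zero, stable rank one and a unique tracial state, and satisfies the following.
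\begin{itemize}
\item[\rm(1)] For every torsion free partially ordered abelian group $G$, generated as a group by a finite set $F$, there is a group homomorphism $\kappa:G\to K_0(A)$ such that
$$
\kappa(x)\geq0\iff x\geq0\qquad\text{for all }x\in F.
$$
\item[\rm(2)] There are projections $r_1,r_2,\dots$ in matrix algebras over $A$ such that
$$
1\precsim r_i\oplus r_i\qquad\text{and}\qquad1\not\precsim r_1\oplus\cdots\oplus r_i\qquad\text{for all }i.
$$
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: The inductive system.} We construct blocks $A_1\to A_2\to\cdots$ with unital connecting maps, and finite sets $\PP_j$ of obstructed pairs over $A_j$ such that $\PP_{j+1}$ contains the image of $\PP_j$. We use the same letter for an element and its later images. One pair in $\PP_j$ is distinguished, and has the form $(1,r_1\oplus\cdots\oplus r_i)$.

Start with $A_1=\mathbb C$ over a point and the distinguished pair $(1,0)$, which has witness $(\theta_1,0)$. When $A_j$ has been constructed, choose a countable dense subset of it. There are two kinds of task.

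A task of the first kind consists of an element $x$ of one of these dense subsets and an integer $m\geq1$. It is carried out on the image of $x$ in the current block, by applying three lemmas in succession.
\begin{itemize}
\item[(a)] By Lemma \ref{rr}, bring $(x+x^*)/2$ within $1/m$ of an invertible self-adjoint element.
\item[(b)] By Lemma \ref{sr}, bring $x$ within $1/m$ of an invertible element.
\item[(c)] Apply Lemma \ref{simple} to $m$ and $a=(x^*x-1/m)_+$, or to $a=1$ if that element is zero. Call the resulting projection $r_{i+1}$, and add $(1,r_1\oplus\cdots\oplus r_{i+1})$ as the new distinguished pair. It is obstructed by Lemma \ref{simple}(4).
\end{itemize}

A task of the second kind consists of a pair $(G,F)$ as in (1). Only the group $G\cong\ZZ^r$ and its finite subsets $F$ and $F\cap G^+$ matter, so countably many such tasks suffice. Let $(A_j,H,c)$ be the current block, over $Z$. Take $X$ and $\kappa$ from Proposition \ref{seed}, and an irreducible representation $\rho:A_j\to B(W)$. Over $Z\sqcup X$, use the module which is $H$ over $Z$ and $W\otimes\theta_1$ over $X$, and the operator $c\oplus1$. The next block and the connecting map are
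$$
A_{j+1}=A_j\oplus(B(W)\otimes C(X)),\qquad a\mapsto(a,\rho(a)\otimes1).
$$
An old witness $(P,Q)$ remains a witness if we extend $P$ by zero and $Q$ by a large trivial bundle over $X$. Regard $\kappa$ as a map into $K^0(X)\subset K_0(A_{j+1})$. For $x\in F\setminus G^+$, write $\kappa(x)=[Q_x]-[P_x]$ with vector bundles over $X$, and choose projections $p_x,q_x$ over the second summand with ranges $P_x,Q_x$. The pairs $(p_x,q_x)$ are obstructed, and we include them in $\PP_{j+1}$.

Each stage creates countably many tasks. By a diagonal enumeration, we can arrange that every task is eventually carried out. Let $A$ be the limit. It is nonzero, separable and unital.

\medskip
\emph{Step 2: Ranks and simplicity.} By (a), the invertible self-adjoint elements are dense in $A_{sa}$. By (b), the invertible elements are dense in $A$. So $A$ has real rank zero and stable rank one.

Let $I$ be a nonzero closed ideal of $A$. There are $j$ and $b\in(A_j)_+$ whose image lies in $I$ and has norm one. Choose $x$ in the dense subset of $A_j$ with $\|x^*x-b\|<1/3$. The image of $(x^*x-1/3)_+$ in $A$ is nonzero and belongs to $I$. By (c) for the task $(x,3)$, it is full. Hence $I=A$.

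\medskip
\emph{Step 3: The trace.} Every $A_j$ has a tracial state, hence so does $A$. Let $h\in A_j$. There are applications of Lemma \ref{simple} after stage $j$ with $m$ arbitrarily large. For such an application and any tracial state $\tau$ on $A$, part (2) of that lemma gives
$$
\tau(h)=\tau(e_1h)+(1-\tau(e_1))\,{\rm tr}(\sigma(h)),
$$
where ${\rm tr}$ is the normalized trace on $B(W)$. Therefore $|\tau(h)-{\rm tr}(\sigma(h))|\leq2\|h\|/m$. It follows that all tracial states agree on $h$.

\medskip
\emph{Step 4: The order.} If $(p,q)\in\PP_j$, then $p\not\precsim q$ over $A$. Otherwise the subequivalence would hold at some finite stage, where the pair is still obstructed, contrary to Lemma \ref{obstruction}. Applied to the distinguished pairs, this gives (2), in view of Lemma \ref{simple}(3).

For (1), let $\kappa:G\to K_0(A)$ be the map coming from the task $(G,F)$. If $x\in F\cap G^+$, then $\kappa(x)$ is the class of a projection. Let $x\in F\setminus G^+$, so that $\kappa(x)=[q_x]-[p_x]$. Since $A$ has stable rank one, it has cancellation of projections. Thus $\kappa(x)\geq0$ would imply $p_x\precsim q_x$, which we have just excluded.
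\end{proof}

\begin{remark}
Apply Lemma \ref{simple}(2) to the normalized traces of the irreducible representations of $A'$. It shows that the connecting maps of our system split exactly into a part with finite dimensional image and a part whose rank is an arbitrarily small proportion of the total in every irreducible representation. This is the conclusion of the decomposition theorem in the form of \cite[Corollary 3.6]{Liu}. What fails here is the passage from ranks to the order of $K_0$.

Three questions are not settled by our method. The finite dimensional quotients of the blocks are used in an essential way in Lemma \ref{rr}, and we do not know whether $A$ can be chosen to be an AH algebra. We realize finite pieces of ordered groups, and do not determine which simple Riesz groups occur as the whole $K_0$-group of such an algebra. Finally, the order on $K_0$ distinguishes $A$ from all $\mathcal Z$-stable algebras, so the theorem does not decide whether ordered $K$-theory is a complete invariant for simple separable nuclear algebras of real rank zero and stable rank one.
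\end{remark}

\begin{corollary}
Let $A$ be the algebra of Theorem \ref{main}.
\begin{itemize}
\item[\rm(1)] For every submonoid $S\subset\ZZ_+$ with finite complement, there is $g\in K_0(A)$ with $\{n\in\ZZ:ng\geq0\}=S$. In particular, $K_0(A)$ is a simple Riesz group which is not weakly unperforated.
\item[\rm(2)] For every $m$, there are $x,y_0,\dots,y_m\in K_0(A)^+$ with $3x\leq2y_j$ for all $j$ and $x\nleq y_0+\cdots+y_m$.
\item[\rm(3)] $A$ is not tracially AF, is not $\mathcal Z$-stable, and has infinite nuclear dimension.
\end{itemize}
\end{corollary}

\begin{proof}
(1) Apply the theorem to $(\ZZ,S)$ and $F=\{-M,\dots,M\}$, where $M$ exceeds all elements of $\ZZ_+\setminus S$ and of a finite generating set of $S$. Put $g=\kappa(1)$. For $n\geq0$, we have $ng\geq0$ exactly when $n\in S$. Suppose that $ng\geq0$ for some $n<0$, and take a nonzero $s\in S\cap F$. Then $-sg=s(ng)+(|n|-1)sg\geq0$, which is impossible as $-s\in F\setminus S$. The choice $S=\{0,2,3,\dots\}$ shows that $K_0(A)$ is not weakly unperforated. The Riesz property follows from real rank zero and cancellation \cite{Zh}.

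(2) Let $G$ be the free abelian group on $x,y_0,\dots,y_m$, and let $G^+$ be the monoid generated by $x$, the $y_j$ and the $2y_j-3x$. This defines a partial order, since the homomorphism with $x\mapsto1$ and $y_j\mapsto2$ is strictly positive on these generators. An element of $G^+$ with a negative coefficient of $x$ has a coefficient at least 2 at some $y_j$. Hence $y_0+\cdots+y_m-x\notin G^+$. Apply the theorem to the set consisting of this element and the generators of $G^+$.

(3) A simple unital $\C^*$-algebra which is tracially AF \cite{Lin1} or $\mathcal Z$-stable \cite{GJS} has a weakly unperforated $K_0$-group. For infinite dimensional simple separable unital algebras, finite nuclear dimension implies $\mathcal Z$-stability \cite{W}.
\end{proof}

\begin{corollary}
There is a simple separable ASH algebra $B$ of real rank zero and stable rank one such that $M_2(B)$ is stable and $B$ is not stable. Moreover, the algebra $A$ of Theorem \ref{main} does not have the corona factorization property.
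\end{corollary}

\begin{proof}
Place the projections $r_i$ in successive diagonal blocks of $A\otimes\K$. Put $s_i=r_1+\cdots+r_i$, and let $B$ be the closure of the union of the algebras $s_i(A\otimes\K)s_i$. As a hereditary subalgebra of $A\otimes\K$, it is simple and has real rank zero and stable rank one. Each $r_i$ comes from a finite stage, so $B$ is an inductive limit of corners of matrix algebras over blocks.

We use the criterion of \cite{HR}: a $\C^*$-algebra with a countable approximate unit of projections is stable if and only if each of its projections is equivalent to a projection orthogonal to it. It suffices to check this on an increasing approximate unit. For $j>i$, the projection $(s_j-s_i)\oplus(s_j-s_i)$ dominates $j-i$ copies of $1_A$. For large $j$ it therefore dominates $s_i\oplus s_i$. So $M_2(B)$ is stable. If $B$ were stable, then $1_A\precsim r_1\oplus r_1\precsim s_i$ for some $i$, contrary to Theorem \ref{main}(2).

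The strict sum $s=\sum_ir_i$ is a projection in the multiplier algebra of $A\otimes\K$. It is full, since $s\oplus s$ dominates the unit. If it were properly infinite, then $1_A\precsim s\oplus s\precsim s$, and again $1_A\precsim s_i$ for some $i$. So there is a full multiplier projection which is not properly infinite, that is, the corona factorization property fails.
\end{proof}

\end{document}
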